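# Fat sets at successors of singulars, partial squares and diamond at the critical cofinality

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $\mu$ be a singular cardinal of any cofinality $\kappa$, and let $\lambda=\mu^+$. We prove in ZFC that there are at least $\lambda^+$ fat stationary subsets of $\lambda$, any two of which have bounded intersection. This strengthens the non-saturation theorems for $\lambda$ of Džamonja–Shelah, Gitik–Shelah and Krueger. The main tool is a partial square sequence which guesses clubs. We construct one on a stationary set of points of cofinality $\theta$, for any regular $\theta$ and $\lambda$ with $\theta^+<\lambda$.

Each of our fat sets carries a weak $\clubsuit$-principle on its points of cofinality $\kappa$, and carries $\diamondsuit$ there if $2^\mu=\lambda$. In particular, $2^\mu=\mu^+$ is equivalent to $\diamondsuit(S^{\mu^+}_{{\rm cf}(\mu)})$ for every singular $\mu$. This solves a problem of Shelah.

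## §0. Introduction.

Let $\mu$ be singular, $\kappa={\rm cf}(\mu)$ and $\lambda=\mu^+$. We study what ZFC proves about the set $S^\lambda_\kappa$ of ordinals below $\lambda$ of the critical cofinality $\kappa$. We ask how far the club filter on this set is from being saturated, and which guessing principles the set carries.

Džamonja and Shelah [DjSh 545, 1.13] proved that the club filter $\mathcal D_\lambda$ restricted to $S^\lambda_\kappa$ is not $\lambda^+$-saturated, provided that $\kappa>\aleph_0$ and some $\theta\in(\kappa,\lambda)$ weakly reflects at $\kappa$. Gitik and Shelah [GiSh 577] removed both hypotheses. Krueger [Kr] then showed that if $\mathcal D_\lambda\restriction S$ is $\lambda^+$-saturated, then $\lambda\setminus S$ is fat.

The proof in [DjSh 545] works by guessing unbounded sets. The proof in [GiSh 577] does not, and guessing on $S^\lambda_\kappa$ has continued to need extra hypotheses. Assume $2^\mu=\lambda$. Shelah [Sh 922] proved $\diamondsuit(S)$ for all stationary $S\subseteq\lambda\setminus S^\lambda_\kappa$. The principle $\diamondsuit(S^\lambda_\kappa)$ was obtained from square for strong limit $\mu$ in [Sh 186, §3], from weak square by Zeman [Ze], and from weak reflection in [Sh 922]. Rinot [Ri 1] derived it, along with non-saturation, from the assumption that a certain ideal $I[S^\lambda_\kappa;\mu]$ contains a stationary set. Whether $2^\mu=\lambda$ alone suffices is asked in [GiSh 577, Problem 7], [Sh 922, Problem 1.4] and [Ri 2, Question 1]. As far as we know, this has been open even for $\mu=\aleph_\omega$ under GCH.

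In §1 we prove, with no hypothesis on the singular cardinal $\mu$, that there are $\mathfrak b_\lambda\ge\lambda^+$ fat subsets of $\lambda$ with pairwise bounded intersections (Main Theorem 1.8). The three non-saturation theorems for $\lambda$ quoted first follow at once. So does a partition of $\lambda$ into $\lambda$ fat sets, which Brodsky and Rinot [BrRi] obtained from $\square(\lambda)$. The central step is Lemma 1.5. It shows that the first few points common to all the clubs of a suitable small model are coherently described by a sequence in that model. This yields partial squares in ZFC (Theorem 1.6), and they take over the role of weak reflection.

In §2 we use this coherence for guessing. The principle $\clubsuit^-_{-\mu}(S^\lambda_\kappa)$ of [DjSh 545, 2.10] turns out to be a theorem of ZFC. If $2^\mu=\lambda$, there is a diamond sequence which guesses every subset of $\lambda$ on a fat set (Theorem 2.3). Consequently
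$$2^\mu=\mu^+\iff\diamondsuit(S^{\mu^+}_{{\rm cf}(\mu)})\qquad\text{for every singular }\mu .$$
In 2.5 we answer [Ri 2, Question 3] and describe the limits of these results.

The proofs use only textbook facts. Arguments adapted from earlier papers are credited where they occur.

**Notation 0.0.** Let $\lambda$ be regular and uncountable.

(0) For regular $\theta<\lambda$, put $S^\lambda_\theta=\{\delta<\lambda:{\rm cf}(\delta)=\theta\}$. Regular cardinals are infinite, and limit ordinals are non-zero.

(1) For $S\subseteq\lambda$, we call $\mathcal D_\lambda\restriction S$ *$\chi$-saturated* if there is no family of $\chi$ stationary subsets of $S$ with pairwise non-stationary intersections.

(2) For a set $C$ of ordinals, ${\rm acc}(C)=\{\alpha\in C:0<\alpha=\sup(C\cap\alpha)\}$ and ${\rm nacc}(C)=C\setminus{\rm acc}(C)$.

(3) $\mathfrak b_\lambda$ is the least size of a subset of ${}^\lambda\lambda$ which is unbounded under eventual domination. It is regular, and $\lambda^+\le\mathfrak b_\lambda\le2^\lambda$. Given fewer than $\mathfrak b_\lambda$ clubs $C$ of $\lambda$, there is a club $E$ such that each $E\setminus C$ is bounded. Indeed, take the limit ordinals closed under a function which eventually dominates all the maps $\alpha\mapsto\min(C\setminus(\alpha+1))$.

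## §1. Almost disjoint fat sets on the successor of a singular cardinal.

Until 1.8, $\lambda$ may be any regular uncountable cardinal.

**Definition 1.0.** Let $\tau<\lambda$ and $A\subseteq\lambda$.

(0) A *$\tau$-copy* is a closed subset of $\lambda$ of order type $\tau+1$. The set $A$ is *$\tau$-fat* if $A\cap E$ includes a $\tau$-copy for every club $E$ of $\lambda$. It is *fat* if it is $\tau$-fat for all $\tau<\lambda$.

(1) A *system* is a sequence $\bar D=\langle D_\delta:\delta<\lambda\rangle$ with $D_\delta\subseteq\delta$. A set $e\subseteq\lambda$ is a *$\bar D$-thread* if
$$D_\delta=e\cap\delta\quad\text{for every }\delta\in e .$$

(2) $A$ is *coherently $\tau$-fat* if there is a system $\bar D$ such that, for every club $E$ of $\lambda$, the set $A\cap E$ includes a $\tau$-copy which is a $\bar D$-thread.

A $\tau$-fat set is $\tau'$-fat for all $\tau'\le\tau$. A fat set has stationary intersection with every $S^\lambda_\theta$. The next fact goes back to Abraham and Shelah [AbSh 146], and we include its short proof.

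**Fact 1.1.** If $A$ is $\theta$-fat for every regular $\theta<\lambda$, *then* $A$ is fat.

**Proof.** We show by induction on $\tau<\lambda$ that $A$ is $\tau$-fat. The zero and successor cases hold because $A$ is stationary.

Let $\tau$ be a limit, let $\langle\tau_\epsilon:\epsilon<\theta\rangle$ be cofinal in $\tau$ with $\theta={\rm cf}(\tau)$, and let $E$ be a club. By the induction hypothesis, for each $\beta<\lambda$ there is $h(\beta)<\lambda$ such that $A\cap E\cap(\beta,h(\beta))$ includes a $\tau_\epsilon$-copy for every $\epsilon<\theta$. Take a $\theta$-copy in $A\cap E$ consisting of ordinals closed under $h$, with increasing enumeration $\langle\alpha_\epsilon:\epsilon\le\theta\rangle$. For each $\epsilon<\theta$ add to it a $\tau_\epsilon$-copy from $A\cap E\cap(\alpha_\epsilon,\alpha_{\epsilon+1})$. The resulting set is closed and has order type at least $\tau+1$, so it has an initial segment which is a $\tau$-copy. $\bigstar_{1.1}$

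**Notation 1.2.** Let $H=H(\lambda^+)$. A family $\mathcal S$ of subsets of $H$ is *stationary* if for every $F:H^{<\omega}\to H$ some member of $\mathcal S$ is closed under $F$. We use two standard properties of a stationary $\mathcal S$.

(0) For every $x\in H$, the family $\{M\in\mathcal S:x\in M\}$ is stationary.

(1) (Pressing down.) If $g(M)\in M$ for all $M\in\mathcal S$, then $g$ is constant on a stationary subfamily.

In 1.3–1.7, $\theta$ is a regular cardinal with $\theta^+<\lambda$.

**Definition 1.3.** A *$\theta$-model* is an $M\prec(H,\in)$ such that

(a) $|M|=\theta^+$ and $\theta^+\cup\{\theta^+,\lambda\}\subseteq M$;

(b) every subset of $M$ of size $\le\theta$ is included in an element of $M$ of size $\le\theta$.

For a $\theta$-model $M$ we put
$$E_M=\bigcap\{E\in M:E\text{ is a club of }\lambda\}.$$
This is a club, as $|M|<\lambda$. We denote by $e_M$ the initial segment of $E_M$ of order type $\theta+1$. Thus $e_M$ is a $\theta$-copy, and it is included in every club that belongs to $M$.

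**Observation 1.4.** The $\theta$-models form a stationary family. Moreover, if $M$ is a $\theta$-model, *then*:

(0) Any $\le\theta$ clubs from $M$ have a common subclub in $M$.

(1) If $a\subseteq\lambda$ has size $\le\theta$, there is a club $E\in M$ with $E\cap a=E_M\cap a$. Here $a$ need be neither an element nor a subset of $M$.

(2) If $\alpha\le\beta<\lambda$ and $[\alpha,\beta]\cap E_M=\emptyset$, then $[\alpha,\beta]\cap E=\emptyset$ for some club $E\in M$.

(3) $E_M\subseteq{\rm acc}(E)$ for every club $E\in M$, and every element of ${\rm nacc}(E_M)$ has cofinality $\theta^+$. Hence all elements of $e_M$ are limit ordinals of cofinality $\le\theta^+$.

**Proof.** Given $F:H^{<\omega}\to H$, build an increasing chain $\langle M_\xi:\xi<\theta^+\rangle$ of elementary submodels of $H$, each of size $\theta$ and closed under $F$, such that $\xi,\theta^+,\lambda,M_\xi\in M_{\xi+1}$. Its union is a $\theta$-model closed under $F$.

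(0) Cover the given clubs by some $X\in M$ of size $\le\theta$, and intersect all the clubs of $\lambda$ that belong to $X$.

(1) For each $\alpha\in a\setminus E_M$ choose a club in $M$ which omits $\alpha$, and apply (0).

(2) The interval $[\alpha,\beta]$ is compact. So it already misses the intersection of finitely many clubs from $M$.

(3) The first assertion holds because ${\rm acc}(E)$ is a club in $M$. In particular, $E_M$ consists of limit ordinals.

Let $\beta\in{\rm nacc}(E_M)$, and fix $\alpha<\beta$ with $[\alpha,\beta)\cap E_M=\emptyset$. For a club $E\in M$ put $\beta_E=\min(E\setminus\alpha)$. As $\beta\in{\rm acc}(E)$, we have $\beta_E<\beta$. By (2) the ordinals $\beta_E$ are cofinal in $\beta$, so ${\rm cf}(\beta)\le|M|=\theta^+$. By (0), any $\le\theta$ of them are bounded by a single $\beta_E$, so ${\rm cf}(\beta)>\theta$.

Finally, the elements of ${\rm acc}(e_M)$ have cofinality $\le\theta$. $\bigstar_{1.4}$

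The rest of the paper depends on the next lemma. Its proof moves downwards by two operations: passing to a point of a ladder, and dropping into a club. Both come from Shelah's club guessing arguments, see [Sh 365, §2] and [GiSh 577, Proposition 3]. The idea of examining the first point of a given cofinality in an intersection of clubs appears in [GiSh 577, Lemma 3]. What we observe is that, starting from any point of $e_M$, these operations reach *every* smaller point of $e_M$.

**Lemma 1.5.** If $M$ is a $\theta$-model, *then* there is a system $\bar D\in M$ such that $e_M$ is a $\bar D$-thread.

**Proof.** By elementarity there is $c:\lambda\times\theta^+\to\lambda$ in $M$ such that $\{c(\beta,\nu):\nu<\theta^+\}$ is a cofinal subset of $\beta$, for every limit $\beta<\lambda$ of cofinality $\le\theta^+$.

**Claim 1.5.a.** If $\alpha\le\delta$ are both in $e_M$, *then* $f(\delta)=\alpha$ for some $f\in M\cap{}^\lambda\lambda$.

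**Proof of 1.5.a.** Fix $\alpha$ and use induction on $\delta$. For $\delta=\alpha$ take the identity.

Let $\delta>\alpha$. By 1.4(3) there is $\nu<\theta^+$ with $\alpha\le c(\delta,\nu)<\delta$. Since $E_M$ is closed and contains $\alpha$, we may put
$$\delta'=\max\bigl(E_M\cap(c(\delta,\nu)+1)\bigr).$$
Then $\alpha\le\delta'<\delta$ and $\delta'\in e_M$. The interval $(\delta',c(\delta,\nu)]$, which may be empty, misses $E_M$. By 1.4(2) it misses some club $E\in M$. Define $g:\lambda\to\lambda$ by
$$g(\beta)=\sup\bigl(E\cap(c(\beta,\nu)+1)\bigr).$$
As $E,c,\nu\in M$, we have $g\in M$. As $\delta'\in E$, we have $g(\delta)=\delta'$. The induction hypothesis gives $f\in M$ with $f(\delta')=\alpha$, and $f\circ g$ is as required. $\bigstar_{1.5.a}$

*Continuation of the proof of 1.5.* Choose a function as in the Claim for each of the $\theta$ pairs $\alpha\le\delta$ from $e_M$. By 1.3(b), all these functions lie in one set $\mathcal F\in M$ of size $\le\theta$. We may assume $\mathcal F\subseteq{}^\lambda\lambda$. The set
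$$a=\{f(\delta):f\in\mathcal F,\ \delta\in e_M\}$$
has size $\le\theta$. So by 1.4(1) there is a club $E^*\in M$ with $E^*\cap a=E_M\cap a$. For all $\delta<\lambda$ let
$$D_\delta=\{f(\delta):f\in\mathcal F\}\cap E^*\cap\delta .$$
The system $\bar D$ is definable from $\lambda$, $\mathcal F$ and $E^*$, so it belongs to $M$.

Let $\delta\in e_M$. The choice of $\mathcal F$ and the inclusion $e_M\subseteq E^*$ give $e_M\cap\delta\subseteq D_\delta$. Conversely,
$$D_\delta\subseteq a\cap E^*\cap\delta\subseteq E_M\cap\delta=e_M\cap\delta .$$
$\bigstar_{1.5}$

**Theorem 1.6.** Suppose that $\theta$ and $\lambda$ are regular and $\theta^+<\lambda$.

*Then* $\lambda$ is coherently $\theta$-fat. Consequently there are $S\subseteq S^\lambda_\theta$, a set $S^+$ with $S\subseteq S^+\subseteq\lambda$, and $\langle D_\delta:\delta\in S^+\rangle$ such that:

(i) $D_\delta$ is a closed subset of $\delta$ of order type $\le\theta$, and it is a club of $\delta$ when $\delta\in S$.

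(ii) If $\beta\in D_\delta$, then $\beta\in S^+$ and $D_\beta=D_\delta\cap\beta$.

(iii) For every club $E$ of $\lambda$, the set $\{\delta\in S:D_\delta\subseteq E\}$ is stationary.

**Proof.** By 1.4, 1.5 and pressing down, there is one system $\bar D$ such that $e_M$ is a $\bar D$-thread for all $M$ in a stationary family $\mathcal S$ of $\theta$-models. Every club $E$ belongs to some $M\in\mathcal S$, and then $e_M\subseteq E$. This proves the first assertion.

Put $S^+=\bigcup\{e_M:M\in\mathcal S\}$ and $S=\{\max(e_M):M\in\mathcal S\}$. Clauses (i) and (ii) are immediate. For (iii), given a second club $E'$, take $M\in\mathcal S$ with $E\cap E'\in M$ and consider $\max(e_M)$. $\bigstar_{1.6}$

**Remark 1.6.a.** When $\lambda$ is the successor of a regular cardinal, such partial squares are due to Shelah ([Sh 351, §4], [Sh 365, 2.14]). At successors of singulars, [DjSh 545, 1.13.a] uses a substitute derived from the approachability ideal [Sh 420]. The sets there are not closed, and they give no coherence at their limit points of cofinality $\kappa$. Weak reflection is used in [DjSh 545] to deal with those points.

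We next separate the sets $e_M$ by measuring how early a club enters their gaps.

**Lemma 1.7.** Let $\mathcal S$ be a stationary family of $\theta$-models.

*Then* there are sets $T_\zeta\subseteq\lambda$ $(\zeta<\mathfrak b_\lambda)$, with pairwise bounded intersections, such that for every $\zeta$ the family $\{M\in\mathcal S:{\rm acc}(e_M)\subseteq T_\zeta\}$ is stationary.

**Proof.** By 1.5 and pressing down, we may assume that there is one system $\bar D$ for which all $e_M$ $(M\in\mathcal S)$ are threads. For each $\beta\in S^\lambda_{\theta^+}$ fix an increasing sequence $\langle c_\beta(\nu):\nu<\theta^+\rangle$ cofinal in $\beta$.

For clubs $E,E'$ and $\nu<\theta^+$, let $T(E,E',\nu)$ be the set of limit $\delta<\lambda$ such that $\sup(D_\delta)=\delta$ and any two consecutive elements $\alpha<\beta$ of $D_\delta$ satisfy
$${\rm cf}(\beta)=\theta^+,\qquad(\alpha,c_\beta(\nu)]\cap E\ne\emptyset,\qquad(\alpha,c_\beta(\nu)]\cap E'=\emptyset .$$

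**Claim 1.7.a.** For every club $E$ there are a club $E'$ and $\nu<\theta^+$ such that ${\rm acc}(e_M)\subseteq T(E,E',\nu)$ for stationarily many $M\in\mathcal S$.

**Proof of 1.7.a.** Let $M\in\mathcal S$ with $E\in M$, and let $\alpha<\beta$ be consecutive in $e_M$. By 1.4(3), ${\rm cf}(\beta)=\theta^+$ and $\beta\in{\rm acc}(E)$. So $(\alpha,c_\beta(\nu)]$ meets $E$ for all large enough $\nu<\theta^+$. There are only $\theta$ such pairs, so one $\nu$ works for all of them.

Each of the intervals $(\alpha,c_\beta(\nu)]$ misses $E_M$. By 1.4(2) and 1.4(0), one club $E'\in M$ misses them all. Since $e_M$ is a $\bar D$-thread, we get ${\rm acc}(e_M)\subseteq T(E,E',\nu)$. The pair $(E',\nu)$ belongs to $M$, and pressing down finishes the proof. $\bigstar_{1.7.a}$

*Continuation of the proof of 1.7.* We choose $E_\zeta,E'_\zeta,\nu_\zeta$ by recursion on $\zeta<\mathfrak b_\lambda$. By 0.0(3), let $E_\zeta$ be a club such that $E_\zeta\setminus E'_\xi$ is bounded for all $\xi<\zeta$. Let $E'_\zeta$ and $\nu_\zeta$ be given by the Claim for $E_\zeta$, and put $T_\zeta=T(E_\zeta,E'_\zeta,\nu_\zeta)$.

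Since $\mathfrak b_\lambda$ is regular and greater than $\theta^+$, some $\nu$ equals $\nu_\zeta$ for $\mathfrak b_\lambda$ many $\zeta$. We keep only these indices. Let $\xi<\zeta$ be two of them, and fix $\eta<\lambda$ with $E_\zeta\setminus\eta\subseteq E'_\xi$. Suppose that $\delta\in T_\xi\cap T_\zeta$ and $\delta>\eta$. Take consecutive $\alpha<\beta$ in $D_\delta$ with $\alpha>\eta$. The interval $(\alpha,c_\beta(\nu)]$ meets $E_\zeta$ and misses $E'_\xi$, which contradicts the choice of $\eta$. Hence $T_\xi\cap T_\zeta\subseteq\eta+1$. $\bigstar_{1.7}$

It remains to treat all $\theta<\mu$ together.

**Main Theorem 1.8.** Let $\mu$ be any singular cardinal, $\kappa={\rm cf}(\mu)$ and $\lambda=\mu^+$.

*Then* there are fat sets $A_\zeta\subseteq\lambda$ $(\zeta<\mathfrak b_\lambda)$, any two of which have bounded intersection.

More precisely, let $\langle\theta_i:i<\kappa\rangle$ be a strictly increasing sequence of regular cardinals with $\theta_0>\kappa$ and supremum $\mu$. We can arrange that each $A_\zeta$ is the union of pairwise disjoint sets $A^i_\zeta$ $(i<\kappa)$, where $A^i_\zeta$ is coherently $\theta_i$-fat.

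**Proof.** Note that $\theta_i^+<\lambda$ for all $i<\kappa$. As in 1.6, fix for each $i$ a system $\bar D^i$ and a stationary family $\mathcal S_i$ of $\theta_i$-models such that $e_M$ is a $\bar D^i$-thread for all $M\in\mathcal S_i$.

**Claim 1.8.a.** After shrinking each $\mathcal S_i$ to a stationary subfamily, we can find pairwise disjoint sets $Y_i\subseteq\lambda$ $(i<\kappa)$ such that ${\rm acc}(e_M)\subseteq Y_i$ for all $M\in\mathcal S_i$.

**Proof of 1.8.a.** For $j<\kappa$ let
$$R_j=\{\delta<\lambda:D^j_\delta\ne\emptyset\ \&\ {\rm cf}(\min D^j_\delta)=\theta_j^+\}.$$
For $M\in\mathcal S_i$ let
$$a_M=\{\min D^j_\delta:\ i<j<\kappa,\ \delta\in e_M\cap R_j\}.$$
This set has size $\le\theta_i$. Its elements lie below $\max(e_M)$ and have cofinality $>\theta_i^+$, so $a_M\cap E_M=\emptyset$ by 1.4(3). By 1.4(1), some club in $M$ misses $a_M$. By pressing down, we shrink $\mathcal S_i$ so that one club $F_i$ misses $a_M$ for all $M\in\mathcal S_i$.

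Let $F=\bigcap_{i<\kappa}F_i$, and shrink each $\mathcal S_i$ once more so that $F$ belongs to all its members. Put
$$W_i=\{\delta\in R_i:\min D^i_\delta\in F\},\qquad Y_i=W_i\setminus\bigcup_{i<j<\kappa}W_j .$$
The sets $Y_i$ are pairwise disjoint.

Let $M\in\mathcal S_i$ and $\delta\in{\rm acc}(e_M)$. Then $\min D^i_\delta=\min E_M$. This ordinal is in $F$ because $F\in M$, and it has cofinality $\theta_i^+$ by 1.4(3). So $\delta\in W_i$. If $\delta$ were in $W_j$ for some $j>i$, then $\min D^j_\delta$ would lie in $a_M\cap F_i$, which is empty. So $\delta\in Y_i$. $\bigstar_{1.8.a}$

*Continuation of the proof of 1.8.* Apply Lemma 1.7 to each of the shrunken families $\mathcal S_i$, obtaining $\langle T^i_\zeta:\zeta<\mathfrak b_\lambda\rangle$. Let
$$A^i_\zeta=T^i_\zeta\cap Y_i,\qquad A_\zeta=\bigcup_{i<\kappa}A^i_\zeta .$$
Since the $Y_i$ are disjoint, for $\xi\ne\zeta$ we have $A_\xi\cap A_\zeta\subseteq\bigcup_{i<\kappa}(T^i_\xi\cap T^i_\zeta)$. This is a union of $\kappa$ bounded sets, so it is bounded.

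The set $A^i_\zeta$ is coherently $\theta_i$-fat, as witnessed by the system $\langle{\rm acc}(D^i_\delta):\delta<\lambda\rangle$.

[Why? Given a club $E$, take $M\in\mathcal S_i$ with $E\in M$ and ${\rm acc}(e_M)\subseteq T^i_\zeta$. Then ${\rm acc}(e_M)\subseteq A^i_\zeta\cap E$. As $\theta_i$ is regular and uncountable, ${\rm acc}(e_M)$ is a $\theta_i$-copy. For $\delta\in{\rm acc}(e_M)$ we have ${\rm acc}(D^i_\delta)={\rm acc}(e_M\cap\delta)={\rm acc}(e_M)\cap\delta$.]

Every regular $\theta<\lambda$ is below some $\theta_i$, because $\mu$ is singular. So $A_\zeta$ is fat by Fact 1.1. $\bigstar_{1.8}$

**Corollary 1.9.** Let $\lambda=\mu^+$ with $\mu$ singular. *Then*:

(1) One family of subsets of $\lambda$ witnesses, for all regular $\rho<\lambda$ at once, that $\mathcal D_\lambda\restriction S^\lambda_\rho$ is not $\mathfrak b_\lambda$-saturated.

(2) If $\mathcal D_\lambda\restriction S$ is $\mathfrak b_\lambda$-saturated, then $\lambda\setminus S$ includes $\mathfrak b_\lambda$ fat sets with pairwise bounded intersections.

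(3) $\lambda$ can be partitioned into $\lambda$ fat sets.

**Proof.** (1) Each $A_\zeta\cap S^\lambda_\rho$ is stationary.

(2) Fewer than $\mathfrak b_\lambda$ of the sets $A_\zeta\cap S$ are stationary. For every other $\zeta$, the set $A_\zeta\setminus S$ is fat.

(3) For $\zeta<\lambda$, the set $A_\zeta\setminus\bigcup_{\xi<\zeta}A_\xi$ differs from $A_\zeta$ by a bounded set, so it is fat. Add the unused ordinals to the first piece. $\bigstar_{1.9}$

## §2. The $\clubsuit^-_{-\mu}(S)$ principle and diamond.

In this section $\mu,\kappa,\lambda$ and $\langle\theta_i:i<\kappa\rangle$ are as in 1.8. We show that the sets constructed there carry guessing sequences. The first principle below is that of [DjSh 545, 2.10], in the form which [Ri 2] denotes by $\clubsuit^-_S$.

**Definition 2.0.** Let $S\subseteq\lambda$ be stationary.

(0) $\clubsuit^-_{-\mu}(S)$ asserts that there are families $\mathcal P_\delta\subseteq[\delta]^{<\mu}$ $(\delta\in S)$, each of size $\le\mu$, such that for every unbounded $Z\subseteq\lambda$ the set
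$$\{\delta\in S:(\exists B\in\mathcal P_\delta)\ \sup(B\cap Z)=\delta\}$$
is stationary.

(1) $\diamondsuit(S)$ asserts that there are sets $X_\delta\subseteq\delta$ $(\delta\in S)$ such that $\{\delta\in S:X_\delta=Z\cap\delta\}$ is stationary for every $Z\subseteq\lambda$.

The passage from coherence to guessing follows the pattern of [Sh 186, §3], [Ze] and [Ri 1], where the coherence is a hypothesis.

**Lemma 2.1.** Suppose that $\theta$ is regular, $\kappa<\theta<\mu$, and $A\subseteq\lambda$ is coherently $\theta$-fat.

*Then* there are sets $B^\delta_j\subseteq\delta$ $(\delta\in A,\ j<\kappa)$ with $|B^\delta_j|\le\theta+\theta_j$ and the following property. For every unbounded $Z\subseteq\lambda$ and every club $E$, there are $j<\kappa$ and a $\theta$-copy $e^*\subseteq A\cap E$ of limit ordinals such that
$$\sup(B^\delta_j\cap Z)=\delta\quad\text{for all }\delta\in e^* .$$

**Proof.** Let $\bar D$ witness the assumption on $A$. We may replace every $D_\delta$ of size $>\theta$ by $\emptyset$, since this affects no thread which is a $\theta$-copy. Write each $\alpha<\lambda$ as an increasing union $\bigcup_{j<\kappa}a^\alpha_j$ with $|a^\alpha_j|\le\theta_j$, and let
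$$B^\delta_j=\bigcup\{a^\alpha_j:\alpha\in D_\delta\}.$$

Given $Z$ and $E$, take a $\theta$-copy in $A\cap E$ which is a $\bar D$-thread and consists of limit points of $Z$. Let $\langle\delta_\epsilon:\epsilon\le\theta\rangle$ be its increasing enumeration. For $\epsilon<\theta$ choose $z_\epsilon\in Z\cap(\delta_\epsilon,\delta_{\epsilon+1})$. As $\kappa<\theta={\rm cf}(\theta)$, there is $j<\kappa$ for which
$$U=\{\epsilon<\theta:z_\epsilon\in a^{\delta_{\epsilon+1}}_j\}$$
is unbounded in $\theta$. As $\theta$ is regular and uncountable, the set
$$e^*=\{\delta_\epsilon:0<\epsilon\le\theta,\ \sup(U\cap\epsilon)=\epsilon\}$$
is a $\theta$-copy.

Let $\delta=\delta_\epsilon\in e^*$. For every $\epsilon'\in U\cap\epsilon$ we have $\delta_{\epsilon'+1}\in D_\delta$, and hence $z_{\epsilon'}\in B^\delta_j$. These $z_{\epsilon'}$ are cofinal in $\delta$. $\bigstar_{2.1}$

The next proof is Shelah's argument from [Sh 922, Claim 2.5], carried out at all the points of a copy simultaneously.

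**Lemma 2.2.** Let $\theta$ and $A$ be as in 2.1, and assume $2^\mu=\lambda$.

*Then* there are sets $X_\delta\subseteq\delta$ $(\delta\in A)$ such that $\{\delta\in A:X_\delta=Z\cap\delta\}$ is $\theta$-fat for every $Z\subseteq\lambda$.

**Proof.** Suppose not, and fix $B^\delta_j$ as in 2.1. As $2^\mu=\lambda$, there is a list $\langle(\alpha_\beta,x_\beta):\beta<\lambda\rangle$ of all pairs $(\alpha,x)$ with $\alpha<\lambda$ and $x:\kappa\times\mu\to\mathcal P(\alpha)$, in which every pair occurs unboundedly often.

For each $j<\kappa$, we choose $Z_{j,\xi}\subseteq\lambda$ and a club $E_{j,\xi}$ by recursion on $\xi<\mu$. At stage $\xi$ put, for $\delta\in A$,
$$V^\delta_{j,\xi}=\{\beta\in B^\delta_j:(\forall\xi'<\xi)\ x_\beta(j,\xi')=Z_{j,\xi'}\cap\alpha_\beta\},$$
$$X^\delta_{j,\xi}=\delta\cap\bigcup\{x_\beta(j,\xi):\beta\in V^\delta_{j,\xi}\}.$$
The sequence $\langle X^\delta_{j,\xi}:\delta\in A\rangle$ does not satisfy the conclusion of the lemma. So we can choose $Z_{j,\xi}$ and $E_{j,\xi}$ such that
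$$\{\delta\in A\cap E_{j,\xi}:X^\delta_{j,\xi}=Z_{j,\xi}\cap\delta\}\ \text{ includes no }\theta\text{-copy}.\tag{$*$}$$

Call $\beta<\lambda$ *correct* if $x_\beta(j,\xi)=Z_{j,\xi}\cap\alpha_\beta$ for all $j<\kappa$ and $\xi<\mu$. For each $\alpha<\lambda$ there are unboundedly many correct $\beta$ with $\alpha_\beta=\alpha$. So we can recursively construct an unbounded set $Z$ of correct ordinals such that
$$\beta'<\beta\text{ are in }Z\ \Longrightarrow\ \beta'<\alpha_\beta .\tag{$**$}$$
Apply 2.1 to $Z$ and the club $E=\bigcap\{E_{j,\xi}:j<\kappa,\ \xi<\mu\}$, obtaining $j$ and $e^*$.

For a fixed $\delta\in e^*$, the sets $V^\delta_{j,\xi}$ $(\xi<\mu)$ form a decreasing sequence of subsets of $B^\delta_j$. So $V^\delta_{j,\xi+1}\ne V^\delta_{j,\xi}$ for at most $\theta+\theta_j$ values of $\xi$. Since $|e^*|=\theta$ and $\theta+\theta_j<\mu$, there is $\xi<\mu$ such that
$$V^\delta_{j,\xi+1}=V^\delta_{j,\xi}\quad\text{for all }\delta\in e^* .$$

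Let $\delta\in e^*$. By this equality, every $\beta\in V^\delta_{j,\xi}$ satisfies $x_\beta(j,\xi)=Z_{j,\xi}\cap\alpha_\beta$. The elements of $Z$ are correct, so $V^\delta_{j,\xi}$ includes $B^\delta_j\cap Z$, which is unbounded in $\delta$. By $(**)$, every ordinal below $\delta$ is therefore below $\alpha_\beta$ for some $\beta\in V^\delta_{j,\xi}$. It follows that $X^\delta_{j,\xi}=Z_{j,\xi}\cap\delta$.

As $e^*\subseteq A\cap E_{j,\xi}$ is a $\theta$-copy, this contradicts $(*)$. $\bigstar_{2.2}$

**Theorem 2.3.** Let $\mu$ be any singular cardinal, $\kappa={\rm cf}(\mu)$ and $\lambda=\mu^+$. Let $A$ be any of the sets $A_\zeta$ of 1.8. *Then*:

(1) There are families $\mathcal P_\delta\subseteq[\delta]^{<\mu}$ $(\delta\in A)$, each of size $\le\kappa$, such that for every unbounded $Z\subseteq\lambda$ the set
$$\{\delta\in A:(\exists B\in\mathcal P_\delta)\ \sup(B\cap Z)=\delta\}$$
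is fat.

(2) If $2^\mu=\lambda$, there are sets $X_\delta\subseteq\delta$ $(\delta\in A)$ such that $\{\delta\in A:X_\delta=Z\cap\delta\}$ is fat for every $Z\subseteq\lambda$.

**Proof.** Write $A$ as the disjoint union of the coherently $\theta_i$-fat sets $A^i$ $(i<\kappa)$ given by 1.8. For (1), apply 2.1 to $A^i$ with $\theta=\theta_i$, and let $\mathcal P_\delta=\{B^\delta_j:j<\kappa\}$ for $\delta\in A^i$. For (2), apply 2.2 to each $A^i$ and take the union of the resulting sequences, whose domains are disjoint.

In both cases, the set on which a given $Z$ is guessed is $\theta_i$-fat for every $i<\kappa$. By Fact 1.1 it is fat. $\bigstar_{2.3}$

**Corollary 2.4.** Let $\mu$ be any singular cardinal, $\kappa={\rm cf}(\mu)$ and $\lambda=\mu^+$. *Then*:

(1) $\clubsuit^-_{-\mu}(S^\lambda_\kappa)$ holds.

(2) $2^\mu=\lambda$ if and only if $\diamondsuit(S^\lambda_\kappa)$ holds.

(3) If $2^\mu=\lambda$, there are $2^\lambda$ fat subsets of $\lambda$ with pairwise bounded intersections.

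**Proof.** Fat sets meet $S^\lambda_\kappa$ in stationary sets. So 2.3 gives (1) and the forward direction of (2), even with any $A_\zeta\cap S^\lambda_\kappa$ in place of $S^\lambda_\kappa$. Conversely, a diamond sequence on $\lambda$ lists all subsets of $\mu$, so it implies $2^\mu=\lambda$.

For (3), use the sets $\{\delta\in A:X_\delta=Z\cap\delta\}$ for $Z\subseteq\lambda$. If $Z$ and $Z'$ differ at $\alpha$, the corresponding sets have no common element above $\alpha$. $\bigstar_{2.4}$

**Concluding Remarks 2.5.** (0) Rinot [Ri 2, Question 3] asks whether $I[S^\lambda_\kappa;\mu]$ must contain a stationary set. For this it is enough to find $d:[\lambda]^2\to\kappa$ with the following properties:

(a) $d(\alpha,\gamma)\le\max\{d(\alpha,\beta),d(\beta,\gamma)\}$ whenever $\alpha<\beta<\gamma$.

(b) $|\{\alpha<\beta:d(\alpha,\beta)\le j\}|<\mu$ for all $\beta<\lambda$ and $j<\kappa$.

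(c) For stationarily many $\gamma\in S^\lambda_{\kappa^+}$, the function $d$ is bounded on the pairs from some stationary subset of $S^\lambda_\kappa\cap\gamma$.

Such a $d$ always exists. Take the sequence of 1.6 for $\theta=\kappa^+$, with $D_\gamma=\emptyset$ for $\gamma\notin S^+$, and take $a^\gamma_j$ as in 2.1. Let $b^\beta_j$ be the least set which contains $\beta$ and includes $a^\gamma_j\cup D_\gamma$ for each of its members $\gamma$. Let $d(\alpha,\beta)$ be the least $j$ with $\alpha\in b^\beta_j$. The sets $b^\beta_j$ increase with $j$ and have size $\le\theta_j$, and $\beta\in b^\gamma_j$ implies $b^\beta_j\subseteq b^\gamma_j$. This gives (a) and (b). For $\gamma\in S$, the function $d$ is $0$ on all pairs from the club $D_\gamma$, which gives (c).

(1) Since $\max(e_M)\in{\rm acc}(e_M)$, Lemma 1.7 shows that $\mathcal D_\lambda\restriction S^\lambda_\theta$ is not $\mathfrak b_\lambda$-saturated, for any regular $\theta$ and $\lambda$ with $\theta^+<\lambda$. This includes the weakly inaccessible case of [GiSh 577].

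(2) The set $S^\lambda_\kappa$ cannot be replaced by an arbitrary stationary subset of it. Even when $2^\mu=\lambda$, diamond can fail on a stationary subset [Sh 186]. Relative to a supercompact cardinal, it can fail on one which reflects stationarily often [GiRi]. Relative to a huge cardinal, the club filter can be $\lambda^+$-saturated on a stationary subset [Es].

(3) The singularity of $\mu$ is needed. GCH is consistent with the failure of $\diamondsuit(S^{\aleph_2}_{\aleph_1})$ (Shelah, see [Ri 2, §1]). Relative to a weakly compact cardinal, it is consistent that $\aleph_2$ has no two disjoint fat subsets (see [BrRi, §1]).

(4) Our method gives no way of placing the points of $e_M$ in a prescribed stationary set. In particular, it does not decide whether $\mathcal D_\lambda\restriction S$ can be $\lambda^+$-saturated for some $S\subseteq S^\lambda_\kappa$ which reflects stationarily often.

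## REFERENCES

Item numbers in [GiSh 577], [Ri 2] and [Sh 922] refer to the arXiv versions.

[AbSh 146] U. Abraham and S. Shelah, Forcing closed unbounded sets, *Journal of Symbolic Logic* (48) 643–657, 1983.

[BrRi] A. M. Brodsky and A. Rinot, Distributive Aronszajn trees, *Fundamenta Mathematicae* (245) 217–291, 2019.

[DjSh 545] M. Džamonja and S. Shelah, Saturated filters at successors of singulars, weak reflection and yet another weak club principle, *Annals of Pure and Applied Logic* (79) 289–316, 1996.

[Es] M. Eskew, Local saturation and square everywhere, arXiv:1901.02821.

[GiRi] M. Gitik and A. Rinot, The failure of diamond on a reflecting stationary set, *Transactions of the AMS* (364) 1771–1795, 2012.

[GiSh 577] M. Gitik and S. Shelah, Less saturated ideals, *Proceedings of the AMS* (125) 1523–1530, 1997; arXiv:math/9503203.

[Kr] J. Krueger, Fat sets and saturated ideals, *Journal of Symbolic Logic* (68) 837–845, 2003.

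[Ri 1] A. Rinot, A relative of the approachability ideal, diamond and non-saturation, *Journal of Symbolic Logic* (75) 1035–1065, 2010.

[Ri 2] A. Rinot, Jensen's diamond principle and its relatives, in *Set Theory and Its Applications*, Contemporary Mathematics (533) 125–156, 2011; arXiv:0911.2151.

[Sh 186] S. Shelah, Diamonds, uniformization, *Journal of Symbolic Logic* (49) 1022–1033, 1984.

[Sh 351] S. Shelah, Reflecting stationary sets and successors of singular cardinals, *Archive for Mathematical Logic* (31) 25–53, 1991.

[Sh 365] S. Shelah, *Cardinal Arithmetic*, Chapter III, Oxford University Press, 1994.

[Sh 420] S. Shelah, Advances in cardinal arithmetic, in *Finite and Infinite Combinatorics in Sets and Logic*, 355–383, Kluwer, 1993.

[Sh 922] S. Shelah, Diamonds, *Proceedings of the AMS* (138) 2151–2161, 2010; arXiv:0711.3030.

[Ze] M. Zeman, Diamond, GCH and weak square, *Proceedings of the AMS* (138) 1853–1859, 2010.
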